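\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\ee}{\mathsf e}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The exact exponent in the interior Hessian estimate]
{The exact exponent in the interior estimate for the quadratic Hessian equation}
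\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension $n\ge2$, the exact exponential rate in the interior second derivative estimate for the quadratic Hessian equation with Dini continuous right-hand side $f\ge1$.
If $|Du|\le M$ in the unit ball, then $\log|D^2u(0)|\le(\Lambda_n+o(1))M$, where $\Lambda_n$ is the first positive zero of the Bessel function of order $(n-3)/2$. This constant is attained for $f\equiv1$.
In a convex domain the rate is given by the first Dirichlet eigenvalues of the hyperplane sections through the point.
Exponential growth occurs only when the normalised solutions develop a corner along such a section.
\end{abstract}

\maketitle

\section{Introduction}

A multi-point maximum principle compares the values of a solution at several points. It can therefore control derivatives of the solution when the data cannot be differentiated. The two-point method of Ishii and Lions \cite{IL} gives gradient bounds in this way. Hung, Liu and Trudinger \cite{HLT} recently reached second derivatives by using three collinear points. In this paper we refine their method so that it yields the best exponent in the resulting estimate.

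We study the equation
\begin{equation}\label{eq:PDE}
 \sigma_2(D^2u)=f(\cdot,u,Du)\quad\text{in }\Omega\subset\R^n
\end{equation}
for solutions whose Hessian lies in the cone $\Gamma_2=\{\sigma_1>0,\ \sigma_2>0\}$.
For $f\equiv1$, the interior Hessian estimate is due to Heinz \cite{Hz} for $n=2$, Warren and Yuan \cite{WY1} for $n=3$, Shankar and Yuan \cite{SY} for $n=4$, and Li and Wu \cite{LW} for all $n$.
Chen, Zhou and Zhu \cite{CZZ} treated H\"older continuous $f=f(x)$. Theorem 1.1 of \cite{HLT} allows $f$ to be Dini continuous in $x$ and Lipschitz continuous in $(u,Du)$.

These estimates depend very nonlinearly on the gradient bound $M$. The proof in \cite{HLT} gives $\exp(CM^2)$, with $C$ depending on $n$ and $f$. For $n=3$ and $f\equiv1$, a bound of the same form was obtained by Wang and Yuan \cite{WaY}. For $n=2$ and $f\equiv1$, Warren and Yuan \cite{WY2} proved the bound $\exp(CM)$, and examples derived from Finn's minimal graphs \cite{Fi} show that exponential growth does occur. We find the precise growth rate in all dimensions.

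Throughout, $u\in C^2(\Omega)$ solves \eqref{eq:PDE} with $D^2u\in\Gamma_2$, and $g(x)=f(x,u(x),Du(x))$. We assume that, for some $Q,M\ge1$ and all $x,y\in\Omega$,
\begin{gather}
 1\le g(x)\le Q,\qquad |Du(x)|\le M,\label{eq:H1}\\
 |g(x)-g(y)|\le\delta\bigl(|x-y|+|u(x)-u(y)|+|Du(x)-Du(y)|\bigr),\label{eq:H2}
\end{gather}
where $\delta$ is continuous and nondecreasing, with $\int_0^1\delta(r)\,dr/r\le N_0$. Thus $f$ need only be Dini continuous in each of its variables. The hypotheses of \cite[Theorem 1.1]{HLT} are the case $\delta(r)=\delta_x(r)+(L_u+L_p)r$.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $\Lambda_n$ be the first positive zero of the Bessel function of order $(n-3)/2$. Assume \eqref{eq:PDE}--\eqref{eq:H2} in $B_1$. Then, for every $\eps>0$ and $R<1$,
\begin{equation}\label{eq:main}
 |D^2u(x)|\le C\exp\Bigl[\Bigl(\frac{\Lambda_n}{\sqrt{1-|x|^2}}+\eps\Bigr)M\Bigr]\qquad\text{for }|x|\le R,
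\end{equation}
where $C=C(n,Q,N_0,R,\eps)$ does not depend on $M$. At no point $x$ can $\Lambda_n$ be replaced by a smaller number, even for smooth solutions with $f\equiv1$.
\end{theorem}

For example, $\Lambda_2=\pi/2$, $\Lambda_3=2.4048\ldots$ and $\Lambda_4=\pi$. The rate depends neither on $Q$ nor on the modulus of continuity of $f$.

The coefficient of $M$ in \eqref{eq:main} is the fundamental frequency of the smallest $(n-1)$-dimensional section of $B_1$ through $x$. To state the general result, let $\Omega$ be a bounded convex domain, and let $\phi\in C(\overline\Omega)$ with $\phi\ge1$. For a domain $E$ in a hyperplane, and for $x\in\Omega$, put
\[
 \lambda(E)^2=\inf_{0\ne\varphi\in C_c^\infty(E)}\frac{\int_E|\nabla\varphi|^2}{\int_E\phi\,\varphi^2},
 \qquad \Lambda(x)=\max_{H\ni x}\lambda(H\cap\Omega),
\]
where $H$ ranges over hyperplanes. Since $\Omega$ is convex, $\lambda(H\cap\Omega)$ depends continuously on $H$, and $\Lambda$ is continuous.

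\begin{theorem}\label{thm:domain}
\emph{(i)} Assume \eqref{eq:PDE}--\eqref{eq:H2} and $g\ge\phi$ in $\Omega$. For every $\eps>0$ and $\Omega'\Subset\Omega$ there is $C=C(n,Q,N_0,\phi,\Omega,\Omega',\eps)$ such that
\[
 |D^2u(x)|\le Ce^{(\Lambda(x)+\eps)M}\qquad\text{for }x\in\Omega'.
\]
\emph{(ii)} Let $\phi$ be smooth on $\overline\Omega$, and let $x_0\in\Omega$ and $\eps>0$. For every large $M$ there are a smooth admissible solution of $\sigma_2(D^2u)=\phi$ in $\Omega$ with $|Du|\le M$, and a point $x_M$, such that
\[
 |D^2u(x_M)|\ge e^{(\Lambda(x_0)-\eps)M},
\]
and $x_M\to x_0$ as $M\to\infty$. If $\phi$ is constant, one may take $x_M=x_0$.
\end{theorem}

Theorem \ref{thm:main} is the case $\Omega=B_1$, $\phi\equiv1$. Part (i) follows from a description of all sequences whose Hessians grow exponentially.

\begin{theorem}\label{thm:rigid}
Let $u_j$ satisfy the hypotheses of Theorem \ref{thm:domain}\,(i), with fixed $Q,N_0,\phi$ and with $M=M_j\to\infty$. Suppose that $u_j/M_j\to v$ locally uniformly, that $x_j\to x_0\in\Omega$, and that
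\[
 L_0=\limsup_{j\to\infty}M_j^{-1}\log|D^2u_j(x_j)|>0.
\]
Then there is a hyperplane $H\ni x_0$ such that $v$ is affine on $H\cap\Omega$, the normal derivative of $v$ jumps across $H\cap\Omega$ by a constant $\kappa\in(0,2]$, and
\[
 L_0\le\tfrac12\,\kappa\,\lambda(H\cap\Omega).
\]
\end{theorem}

\begin{remark}
These results identify the exponent, but not the subexponential factor. We do not know whether \eqref{eq:main} holds with $\eps=0$. The dependence of $C$ on $\eps$ comes from a compactness argument and is not explicit.
\end{remark}

The proof bounds the change of slope of $u$ along short chords. We first show that lowering this quantity by an amount $K$ shortens the admissible chords by a factor $e^{-CK}$, with a crude constant $C$. For this we measure chords in a projective metric. We then show that, where the Hessian is exponentially large, the limit $v$ has a corner along a hyperplane. This fixes the direction of the relevant chords, and an eigenfunction of the section can then serve as cutoff.

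Several ingredients are borrowed. The three-point function with a moving middle point, its reflected variation, and the use of a concave profile to absorb Dini data come from \cite{HLT}. Localisation by $w-u$ follows Chou and Wang \cite{CW}. The duality between barriers and Jensen measures is standard in the theory of hulls; compare \cite{DF,HL}. Proposition \ref{prop:flat} is related to Mooney's theorem \cite{Mo} that a solution of $\sigma_2=1$ cannot touch a harmonic function on a minimal hypersurface from below. Lemma \ref{lem:lip} is a variant of a lemma of He \cite[Lemma 3.2]{He}. The examples use the partial Legendre transform, which linearises the operator $u_{11}\Delta'u-|D'u_1|^2$; see \cite{Do}.

Section 2 contains the three-point calculations and the crude estimate. Theorems \ref{thm:rigid} and \ref{thm:domain}\,(i) are proved in Section 3, and Theorem \ref{thm:domain}\,(ii) in Section 4. The appendices contain the matrix inequalities and the Lipschitz estimate.

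\section{Interior estimate with a linear exponent}

We write $m=n-1$, $\Gamma=\overline\Gamma_2$ and $\hat k=k/|k|$. For symmetric matrices, $\langle A,B\rangle=\tr AB$, $A[\xi,\zeta]=\xi^TA\zeta$ and $A[\xi]=A[\xi,\xi]$. For $\theta\in\Sph$, put
\[
 \pi_\theta=I-\theta\otimes\theta,\qquad \Delta_\theta w=\langle\pi_\theta,D^2w\rangle.
\]
The notation $S(A)$, $q(b)$ and $b^\circ$ is defined in Appendix A. To \emph{contract} an inequality in $\xi$ with a matrix $a\ge0$ means to write $a=\sum\xi_i\otimes\xi_i$ and sum over $\xi=\xi_i$. Constants written $C_n$ depend only on $n$.

\subsection{Three-point function}

A \emph{chord} is a triple $(x,k,\tau)$ with $k\ne0$ and $0<\tau<1$. Its middle point is $x$, its length is $|k|$, and its endpoints are
\[
 y=x+(1-\tau)k,\qquad z=x-\tau k.
\]
Put $\mu=\tau(1-\tau)$. The change of slope along the chord is
\[
 \cS=\frac{u(y)-u(x)}{|y-x|}-\frac{u(x)-u(z)}{|x-z|}.
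\]
It is at most the diameter of $Du([z,y])$, so $\cS\le2M$.

\begin{definition}
Property $\cP(K,d,U)$ holds if every chord of length at most $d$ with middle point in $U$ lies in $\Omega$ and satisfies $\cS\le K$.
\end{definition}

Given a function $\Theta(x,k)$, we consider
\begin{equation}\label{eq:Z}
 Z=\tau u(y)+(1-\tau)u(z)-u(x)-\mu\,\Theta(x,k)=\mu\bigl(|k|\,\cS-\Theta\bigr).
\end{equation}
For the functions $\Theta$ used below, $Z$ extends continuously by zero to $k=0$ and to $\mu=0$. Let $X,Y,W$ be the Hessians of $u$ at $x,y,z$, and put
\[
 \bar Y=\tau Y+(1-\tau)W,\qquad \hat Y=(1-\tau)Y+\tau W,\qquad J=Du(y)-Du(z).
\]

\begin{lemma}\label{lem:var}
At an interior local maximum of $Z$,
\begin{equation}\label{eq:first}
 J=D_k\Theta,\qquad \tau Du(y)+(1-\tau)Du(z)-Du(x)=\mu D_x\Theta,\qquad \hat Y[k]\le D_k^2\Theta[k].
\end{equation}
For all $\xi\in\R^n$ and $h\in\R$,
\begin{equation}\tag{R}\label{eq:R}
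 \bar Y[\xi-hk]+2hJ\cdot\xi-2h^2(J\cdot k-\Theta)\le X[\xi]+2(1-2\tau)h\,D_x\Theta\cdot\xi+\mu D_x^2\Theta[\xi].
\end{equation}
If $k(\cdot)$ is a $C^2$ vector field with $k(x)=k$ and $Dk(x)=B$, then
\begin{equation}\tag{T}\label{eq:T}
 \tau Y[\xi+(1-\tau)B\xi]+(1-\tau)W[\xi-\tau B\xi]+\mu D^2\bigl(J\cdot k(\cdot)-\Theta(\cdot,k(\cdot))\bigr)[\xi]\le X[\xi].
\end{equation}
\end{lemma}

\begin{proof}
The relations \eqref{eq:first} come from varying $k$ and $x$ separately. For \eqref{eq:R}, differentiate $Z$ twice along $s\mapsto(x+s\xi,k,\tau+sh)$; both endpoints then move with velocity $\xi-hk$. For \eqref{eq:T}, differentiate twice along $s\mapsto(x+s\xi,k(x+s\xi),\tau)$.
\end{proof}

\subsection{Estimates by variations}

We now choose a logarithmic profile. Fix $\beta>0$ and $0\le c\le c_0$, where $c_0=c_0(n)$ is small. When $c>0$ we work in $|x|\le1$. Introduce the dual norms
\[
 |k|_x^2=|k|^2+\frac{c\,(x\cdot k)^2}{1-c|x|^2},\qquad \|J\|_x^2=|J|^2-c\,(x\cdot J)^2.
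\]
Their useful feature is that $\|J\|_x$ is constant in $x$ along hyperplanes orthogonal to $J$. Given $0<K_0<K$, $\ell>0$, and a cutoff $\psi=w-\varkappa u$ with $w\in C^2$ and a constant $\varkappa\in[0,1]$, define on $\{\psi>0\}$
\begin{equation}\label{eq:Theta}
 \Theta=\eta\,\vartheta(r),\qquad \eta=\ell\psi^2,\qquad r=\frac{|k|_x}{\eta},\qquad \vartheta(r)=r\Bigl(K_0+\frac{\log(1+r)}\beta\Bigr).
\end{equation}
We restrict to $r\le r_1=e^{\beta(K-K_0)}-1$. If $\cS\le K$, then $Z\le0$ on $r=r_1$. If $Z\le0$ everywhere and $r_1\ge1$, then
\begin{equation}\label{eq:out}
 \cS\le K_0+\beta^{-1}\log2\qquad\text{whenever }c\,x=0\text{ and }|k|\le\ell\psi(x)^2.
\end{equation}

We let $K\to\infty$, assuming that, for some fixed $\gamma_0>0$,
\begin{equation}\label{eq:regime}
 K_0\ge\gamma_0K,\qquad \ell(1+r_1)\le e^{-\gamma_0K},\qquad |\psi|+|D\psi|+|D^2w|\le1/\gamma_0.
\end{equation}
The symbol $\ee$ denotes various nonnegative quantities bounded by $Ce^{-K/C}$, where $C=C(n,Q,\beta,\gamma_0)$. In the next lemma only $D^2u\in\Gamma_2$ and $1\le g\le Q$ are used.

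\begin{lemma}\label{lem:log}
Assume \eqref{eq:regime}, and let $Z$ have an interior local maximum at a chord with $\psi(x)>0$ and $r<r_1$. Then $|J|\ge K_0$, and there is $\theta\in\Sph$ with $|\theta-\hat J|\le\ee$ and $|\theta-\hat k|\le C_nc+\ee$ such that
\begin{equation}\label{eq:key}
 \bigl(1-C_nc-o(1)\bigr)\bigl(4\beta^2g_*\psi^2+2|\pi_\theta D\psi|^2\bigr)+2\psi\,\Delta_\theta w\le o(1)\,\psi,
\end{equation}
where $g_*=\min\{g(y),g(z)\}$.
\end{lemma}

\begin{proof}
\emph{Step 1. Preliminary bounds.} We have
\[
 r\vartheta'-\vartheta=\frac{r^2}{\beta(1+r)},\qquad \vartheta''=\frac{2+r}{\beta(1+r)^2}.
\]
The condition $J=D_k\Theta$ gives $\|J\|_x=\vartheta'(r)$ and
\begin{equation}\label{eq:V}
 k=r\eta(x)V(x),\qquad\text{where}\quad V(x')=\frac{J-c\,(x'\cdot J)\,x'}{\|J\|_{x'}}.
\end{equation}
In particular, $|\hat k-\hat J|\le C_nc$ and $(\hat k\cdot\hat J)^2=|\hat k|_x^2\,(1-c\,(x\cdot\hat J)^2)$. Put
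\[
 p=\frac1{\beta\eta(1+r)},\qquad \bar p=\frac\Theta{|k|^2},\qquad \hat p=\frac{2+r}{1+r}\,p\,|\hat k|_x^2.
\]
Then $J\cdot k-\Theta=p|k|_x^2$ and $D_k^2\Theta[k]=\hat p|k|^2$. From \eqref{eq:first}, and from \eqref{eq:R} with $\xi=0$,
\begin{equation}\label{eq:ceil}
 \bar Y[\hat k]\le3p,\qquad \hat Y[\hat k]\le\hat p\le3p.
\end{equation}
Moreover,
\[
 \frac{|J|}{|k|}\ge\bar p\ge\frac{K_0}{|k|},\qquad \frac p{\bar p}\le\frac1{\beta K_0},\qquad |k|+\frac1p\le\ee.
\]
Direct differentiation gives
\begin{align*}
 D_x\Theta&=-(r\vartheta'-\vartheta)D\eta+\vartheta'D_x|k|_x,\\
 D_x^2\Theta&=-(r\vartheta'-\vartheta)D^2\eta+\vartheta'D_x^2|k|_x+\eta^{-1}\vartheta''\bigl(D_x|k|_x-rD\eta\bigr)^{\otimes2},\\
 D^2\eta&=2\ell\,(D\psi\otimes D\psi+\psi D^2w-\varkappa\psi X).
\end{align*}
Hence $|D_x\Theta|\le\ee$ and $X+\mu D_x^2\Theta=\tilde X+O(\ee)$, where
\[
 \tilde X=\bigl(1+2\mu\varkappa\ell\psi(r\vartheta'-\vartheta)\bigr)X=(1+O(\ee))X.
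\]
Taking $\xi=k$ and $h=1$ in \eqref{eq:R} gives $\tilde X[\hat k]\ge\bar p$. Let $a=S(X)/\tr X$, so that $\tr a=m$. Since $\tr\tilde X\ge\bar p$,
\begin{equation}\label{eq:aX}
 \langle a,\tilde X\rangle\le8Q/\bar p.
\end{equation}

\emph{Step 2. The matrix $a$ is close to $\pi_{\hat J}$.} Take $h=2\xi\cdot k/|k|^2$ in \eqref{eq:R}. Then $\xi-hk$ is the reflection of $\xi$ across $k^\perp$. After contraction with $a$, the term containing $\bar Y$ is nonnegative by \eqref{eq:garding}, so
\[
 4\,|J|\,|k|^{-1}a[\hat k,\hat J]\le C_np+\ee/|k|.
\]
Thus $a[\hat k,\hat J]\le o(1)$, and $a[\hat J]\le C_nc+o(1)$ is small.

Next take $h=J\cdot\xi/J\cdot k$. Then $\xi-hk=\Pi\xi$, where $\Pi$ is the projection onto $J^\perp$ along $k$. Contraction with $a$ gives
\[
 \langle G,\bar Y\rangle+2\bar p\,a[\hat J]\le\ee/|k|,\qquad G=\Pi a\Pi^T.
\]
By \eqref{eq:rankone}, $|a-\pi_{\hat J}|^2\le2a[\hat J]$. Hence $G\hat J=0$ and $|G^\circ|^2\le|G-\pi_{\hat J}|^2\le C_na[\hat J]$. By \eqref{eq:noise} and \eqref{eq:sing}, $q(G+C_na[\hat J]\,\hat k\otimes\hat k)\ge0$ for a suitable $C_n$, provided $c_0$ is small. Now \eqref{eq:garding} and \eqref{eq:ceil} give $\langle G,\bar Y\rangle\ge-C_np\,a[\hat J]$. Since $p/\bar p\to0$, we conclude that $a[\hat J]\le\ee$ and $|a-\pi_{\hat J}|\le\ee$.

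Write $a=a_0+\alpha_0\,\hat k\otimes\hat k$, where $\alpha_0\ge0$ and $a_0\ge0$ is singular. Then $\alpha_0\le\ee$, and $a_0$ has a unit null vector $\theta$ with $|\theta-\hat J|\le\ee$. From $q(a)\ge0$, \eqref{eq:noise}, \eqref{eq:sing} and \eqref{eq:aX},
\begin{equation}\label{eq:a0}
 |a_0^\circ|^2\le2\alpha_0,\qquad \langle a_0,\tilde X\rangle\le8Q/\bar p-\alpha_0\bar p.
\end{equation}

\emph{Step 3. Translation.} Apply \eqref{eq:T} with $k(x')=r\eta(x')V(x')$, keeping $r$ and $J$ fixed. Since $|V(x')|_{x'}=1$,
\[
 J\cdot k(x')-\Theta(x',k(x'))=\eta(x')\bigl(r\|J\|_{x'}-\vartheta(r)\bigr).
\]
Here $\|J\|_{x'}$ is a function of $x'\cdot\hat J$ whose first two derivatives are $O(K)$, and $|a_0\hat J|\le\ee$. Put
\[
 s=|\pi_\theta D\psi|,\qquad \mathcal E=\frac{\ell r^2}{\beta(1+r)}.
\]
Contract \eqref{eq:T} with $a_0$, move the $X$-term of $D^2\eta$ to the right, and use \eqref{eq:a0}. This gives
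\begin{equation}\label{eq:contr}
 \tau\langle G_{1-\tau},Y\rangle+(1-\tau)\langle G_{-\tau},W\rangle+\mu\mathcal R\le8Q/\bar p-\alpha_0\bar p,
\end{equation}
where $G_t=(I+tB)a_0(I+tB)^T$ and
\begin{equation}\label{eq:Rest}
 \mathcal R=2\mathcal E\bigl((1-\ee)s^2+\psi\Delta_\theta w-\ee\psi\bigr)-\ee\,r\ell\psi(s+\psi).
\end{equation}

We have $|B|\le\ee$. For a unit vector $\xi\perp\theta$, \eqref{eq:V} gives
\[
 B\xi=r(D\eta\cdot\xi)V-\varsigma\xi+O(\ee\,r\eta),\qquad \varsigma=\frac{c\,r\eta\,(x\cdot J)}{\|J\|_x},\qquad |V\cdot\xi|\le C_nc+\ee.
\]
Therefore, for $|t|\le1$,
\[
 \Bigl||\xi+tB\xi|^2-(1-t\varsigma)^2\Bigr|\le C_n|t|\,b,\qquad b=r\ell\psi\bigl((c+\ee)s+\ee\psi\bigr).
\]
The matrix $G_t$ is singular, and its nonzero eigenvalues are those of $a_0^{1/2}(I+tB)^T(I+tB)a_0^{1/2}$ on $\theta^\perp$. Hence $|G_t^\circ|^2\le C_n(\alpha_0+t^2b^2)$. Also $G_t=\pi_{\hat J}+O(\ee)$. By \eqref{eq:noise} and \eqref{eq:sing}, for a suitable $C_n$ and for $0\le\alpha_1,\alpha_2\le\ee$,
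\[
 q\Bigl(G_t+\bigl(C_n\alpha_0+\alpha_1+t^2(C_nb^2+\alpha_2)\bigr)\hat k\otimes\hat k\Bigr)\ge s_*(\alpha_1+t^2\alpha_2),
 \qquad s_*=(\hat k\cdot\hat J)^2-\ee\ge\tfrac12.
\]
Apply \eqref{eq:garding} to $Y$ and $W$ with these matrices, and bound the added terms by \eqref{eq:ceil}. The cost $3C_np\alpha_0$ is absorbed by $\alpha_0\bar p$. So \eqref{eq:contr} yields
\begin{multline*}
 2\sqrt{g_*s_*}\Bigl(\tau\sqrt{\alpha_1+(1-\tau)^2\alpha_2}+(1-\tau)\sqrt{\alpha_1+\tau^2\alpha_2}\Bigr)\\
 -3p\alpha_1-\mu\hat p\alpha_2+\mu(\mathcal R-C_npb^2)\le8Q/\bar p.
\end{multline*}
The choices $(\alpha_1,\alpha_2)=(1/(18p^2),0)$ and $(0,4g_*s_*/\hat p^2)$ give, respectively,
\[
 \frac1{6p}+\mu(\mathcal R-C_npb^2)\le\frac{8Q}{\bar p},\qquad
 \mu\Bigl(\frac{4g_*s_*}{\hat p}+\mathcal R-C_npb^2\Bigr)\le\frac{8Q}{\bar p}.
\]
Combine these with weights $48Qp/\bar p=o(1)$ and $1-48Qp/\bar p$. The right-hand side cancels, and we may divide by $\mu$:
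\begin{equation}\label{eq:almost}
 (1-o(1))\,4g_*s_*/\hat p+\mathcal R\le C_npb^2.
\end{equation}
Finally, we have
\begin{gather*}
 \frac{s_*}{\hat p}\ge(1-c-\ee)\frac{1+r}{(2+r)p},\qquad
 \frac{1+r}{(2+r)p}=\beta\ell\psi^2\frac{(1+r)^2}{2+r}\ge\beta^2\psi^2\mathcal E,\\
 pb^2=\mathcal E\bigl((c+\ee)s+\ee\psi\bigr)^2,\qquad
 r\ell\psi(s+\psi)\le\frac1p+\mathcal E(s+\psi)^2.
\end{gather*}
Inserting these in \eqref{eq:Rest} and \eqref{eq:almost}, and dividing by $\mathcal E$, we obtain \eqref{eq:key}.
\end{proof}

\subsection{Dini control and the linear exponent}

\begin{proposition}\label{prop:crude}
Assume \eqref{eq:PDE}--\eqref{eq:H2} and $\cP(K,d,\overline B_\rho(x_0))$, where $\rho\le1$ and $d\le1/M$. Then
\[
 |D^2u(x_0)|\le Cd^{-1}e^{C_nK/\rho},\qquad C=C(n,Q,N_0,\rho).
\]
\end{proposition}

\begin{proof}
Let $x_0=0$. We may decrease $d$ by a factor depending on $n,Q,N_0,\rho$.

\emph{Step 1. One reduction.} We claim that there are $\eps_0=\eps_0(n)\in(0,1)$ and $K_*=K_*(n,Q)\ge1$ such that, for $K\ge K_*$ and $d\le1$,
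\begin{equation}\label{eq:step}
 \cP(K,d,\overline B_1)\quad\Longrightarrow\quad\cP\bigl((1-\eps_0)K,\,de^{-2nK},\{0\}\bigr).
\end{equation}
Use \eqref{eq:Theta} with a small fixed $c=c(n)>0$ and
\[
 \beta=n,\qquad \psi=w=1-|x|^2,\qquad K_0=\frac K{\sqrt{1+c/16}},\qquad \ell(1+r_1)=de^{-K}.
\]
If $Z$ is positive somewhere, it has an interior positive maximum. There $K\ge\cS>K_0|\hat k|_x$, so $|x\cdot\hat k|\le1/4$. Hence the vector $\theta$ of Lemma \ref{lem:log} satisfies $|x\cdot\theta|\le1/2$, and
\[
 |\pi_\theta D\psi|^2\ge4|x|^2-1=3-4\psi,\qquad \Delta_\theta w=-2m.
\]
Then \eqref{eq:key} gives $2n^2\psi^2-4n\psi+3\le o(1)$. This is impossible for large $K$, since the left side is at least $1$. Thus $Z\le0$. As $\ell\ge de^{-2nK}$, \eqref{eq:step} follows from \eqref{eq:out}.

\emph{Step 2. Iteration.} Put $K_i=(1-\eps_0)^iK$ and $\rho_i=\rho_0(1-\eps_0)^{i/2}$, with $\rho_0$ chosen so that $\sum\rho_i=\rho/2$. Let $d_0=d\le\rho_0$ and $d_{i+1}=d_ie^{-2nK_i/\rho_i}$. As long as $K_i\ge K_*$, we have $d_i\le\rho_i$, and \eqref{eq:step} applies to the functions $\rho_i^{-2}u(\bar x+\rho_i\,\cdot)$. It gives $\cP(K_{i+1},d_{i+1},\cdot)$ on a ball whose radius is smaller by $\rho_i$. Since $\sum K_i/\rho_i\le C_nK/\rho$, we arrive at
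\[
 \cP(K_*,d_*,\overline B_{\rho/2}),\qquad d_*=de^{-C_nK/\rho}.
\]

\emph{Step 3. Dini control.} We may assume $\delta\le Q$. Replacing $\delta(r)$ by its mean over $[r,2r]$, we may also assume that $\delta$ is $C^1$ for $r>0$. Put
\[
 L=4K_*/\rho^2,\qquad \chi(\omega)=N\bigl(L\omega+\delta(C_2\omega)\bigr),
\]
where $N\ge40n$ and $C_2$ will depend only on $n$ and $Q$. Define $\omega(d)$ as the inverse of the convex function
\[
 d(\omega)=\frac\omega A\exp\int_0^\omega\frac{\chi(s)}s\,ds,
\]
with $A$ chosen so that $\omega(d_*)=K_*$. Then $\omega$ is concave,
\[
 \omega'(0)=A\le\frac C{d_*},\qquad \frac{\omega}{d\,\omega'}=1+\chi(\omega).
\]
On $(0,d_*]$ we have $\omega'\ge1/(Cd_*)$. We may therefore assume that $\omega'\ge1+M+L$ and $d_*\le1/5$.

Take $\Theta=|k|\bigl(\omega(|k|)+L|x|^2\bigr)$ for $|x|\le\rho/2$ and $|k|\le d_*$. Then $Z\le0$ when $|x|=\rho/2$ or $|k|=d_*$. If $Z\le0$ everywhere, letting $k\to0$ at $x=0$ gives $D^2u(0)\le2AI$. Since $|D^2u|\le\Delta u$, the proposition follows. So suppose that $Z$ has an interior positive maximum, with $k=de_1$, where $d$ now denotes the length of this chord. Put
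\[
 P=2\omega'(d),\qquad G=\chi P+L|x|^2/d.
\]
Note that $LdP\le2L\omega/\chi\le1/(20n)$. We have $J=(\omega+d\omega'+L|x|^2)e_1$. Use \eqref{eq:R} first with $\xi=0$, and then with $h=\xi_1/d$. Since $4L|x||\xi_1||\xi|\le L|x|^2\xi_1^2/d+4Ld|\xi|^2$, we obtain
\begin{equation}\label{eq:D1}
 \bar Y_{11}\le P,\qquad \bar Y[(0,\xi')]+(P+G)\xi_1^2\le X[\xi]+5Ld\,|\xi|^2.
\end{equation}
In particular, $X_{11}\ge P/2$. Let $a=S(X)$, with $\alpha,a',t$ as in \eqref{eq:block}. For $s\ge0$ put $b_s=\diag(\alpha+s,a')$. Contracting \eqref{eq:D1} with $a$ gives
\begin{equation}\label{eq:D2}
 \langle b_s,\bar Y\rangle\le2g(x)-\alpha G+sP+5Ld\tr a.
\end{equation}

We claim that
\begin{equation}\label{eq:D3}
 1/P+\tr a/P^2\le C(n,Q)\,\alpha.
\end{equation}
If $\alpha\ge t/4$, this follows from $4n\alpha\ge\tr a\ge P/2\ge1$. Otherwise take $s=t/(2P^2)$. Then $q(b_s)\ge st/2$, so $\langle b_s,\bar Y\rangle\ge t/P$ by \eqref{eq:garding}. Now \eqref{eq:D2} and $\tr a\le nt$ give $t\le8QP$. Since $\alpha t\ge q(a)\ge1$, \eqref{eq:D3} follows.

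Let $\delta_*=\max\{|g(y)-g(x)|,|g(z)-g(x)|\}\le Q$. As $q(b_0)\ge g(x)$, \eqref{eq:garding} gives $\langle b_0,\bar Y\rangle\ge2g(x)-\sqrt Q\,\delta_*$. By \eqref{eq:D2} with $s=0$, \eqref{eq:D3} and $dP\le2\omega$,
\begin{equation}\label{eq:D4}
 \chi+\frac{L|x|^2}{2\omega}\le\frac GP\le C_1(\delta_*+LdP),\qquad C_1=C_1(n,Q).
\end{equation}
The right side is at most $C_1(Q+1)$. Hence $L|x|^2$ and $|J|$ are at most $C(n,Q)\,\omega$. By \eqref{eq:first} and $Ld\le\omega$, the same holds for $|Du(y)-Du(x)|$ and $|Du(z)-Du(x)|$. Also $(1+M)d\le\omega$. Thus \eqref{eq:H2} gives $\delta_*\le\delta(C_2\omega)$, with $C_2=C_2(n,Q)$ independent of $N$. Now \eqref{eq:D4} implies $\chi\le2C_1(\delta(C_2\omega)+L\omega)$, which is a contradiction if $N>2C_1$.
\end{proof}

\section{The sharp exponent}

Let $u_j$ and $v$ be as in Theorem \ref{thm:rigid}, and put $v_j=u_j/M_j$. Then $v$ is $1$-Lipschitz, and the Hessians of its mollifications lie in $\Gamma$. In particular, $v$ is subharmonic in $\Omega$ and on every hyperplane section. Fix a convex domain $D\Subset\Omega$ containing $x_0$.

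\subsection{Creases of the limit}

Let
\[
 \partial v(x)=\bigcap_{r>0}\overline{\operatorname{conv}}\,Dv(B_r(x))
\]
be the generalised gradient. Its diameter is upper semicontinuous in $x$. A \emph{blow-up} at $x$ is a limit of $(v(x+t\,\cdot)-v(x))/t$ along a sequence $t\to0$.

\begin{lemma}\label{lem:clarke}
\emph{(a)} If $y_j\to x$, then every limit point of $Dv_j(y_j)$ lies in $\partial v(x)$.

\emph{(b)} If $v_0$ is a blow-up at $x$, then $\partial v(x)=\overline{\operatorname{conv}}\,Dv_0(B_1)$.

\emph{(c)} If $v$ is affine on a hyperplane $H$ near $x\in H$, then the blow-up at $x$ is unique and is linear on each side of $H$. Hence $\partial v(x)$ is a segment orthogonal to $H$, whose length is the jump of the normal derivative.
\end{lemma}

\begin{proof}
A compact convex set is the intersection of the closed balls containing it. Let $\overline B_R(p_0)$ contain $Dv(B_r(x))$. Apply Lemma \ref{lem:lip} to $v_j-p_0\cdot x$, with comparison function $v-p_0\cdot x$. Since $\sigma_2(D^2v_j)\le Q/M_j^2$, we get $|Dv_j(y_j)-p_0|\le R+o(1)$, and (a) follows. The estimate of Lemma \ref{lem:lip} passes to $v$, with $Q=0$. Comparing the rescalings of $v$ with $v_0$ in the same way gives the inclusion $\subset$ in (b). The other inclusion holds by weak convergence of the gradients.

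Part (c) is a standard fact about subharmonic functions; compare \cite[Chapter 11]{CS}. Assume $x=0$ and $v=0$ on $H=\{x_1=0\}$. The quantity $c(r)=\sup_{B_r^+}v/x_1$ decreases to a limit $c_*$ as $r\downarrow0$, so every blow-up satisfies $v_0\le c_*x_1$ for $x_1>0$. If equality fails somewhere, it fails everywhere in $\{x_1>0\}$. Then, along a sequence $r\to0$, the nonpositive subharmonic functions $v(r\,\cdot)/r-c(r)x_1$ lie below a negative constant on a fixed cap of the hemisphere. Hopf's lemma gives $c(r/2)\le c(r)-s$ for a fixed $s>0$, a contradiction. The other side is treated in the same way.
\end{proof}

\begin{definition}
A \emph{crease} is a nonempty section $H\cap D$ on which $v$ is affine, and across which its normal derivative has a constant jump $\kappa>0$. A \emph{barrier} at $\bar x\in D$ is a function $w\in C^2(\R^n)$ such that
\[
 \Delta_\theta w>0\ \text{ on }\overline D\times\Sph,\qquad w<v\ \text{ on }\partial D,\qquad w(\bar x)>v(\bar x).
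\]
\end{definition}

By Lemma \ref{lem:clarke}\,(c), distinct creases are disjoint. The blow-ups also show that the measure $\Delta v$ has $m$-dimensional density $\kappa$ along a crease. Hence, for each $\eps>0$, a compact subset of $D$ meets only finitely many creases with $\kappa\ge\eps$.

\begin{proposition}\label{prop:flat}
If there is no barrier at $\bar x\in D$, and $\partial v(\bar x)$ is not a point, then $\bar x$ lies on a crease.
\end{proposition}

\begin{proof}
\emph{Step 1. A Jensen measure.} The affine space of triples $(\Delta_\theta w,\ v-w,\ w(\bar x)-v(\bar x))$ misses the open cone of positive elements of $C(\overline D\times\Sph)\times C(\partial D)\times\R$. The Hahn--Banach theorem gives measures $\mm\ge0$ on $\overline D\times\Sph$ and $\nu\ge0$ on $\partial D$, and a number $c_*\ge0$, not all zero, such that
\begin{equation}\label{eq:jensen}
 \int\varphi\,d\nu-c_*\varphi(\bar x)=\int\Delta_\theta\varphi\,d\mm\quad(\varphi\in C^2),\qquad \int v\,d\nu\le c_*v(\bar x).
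\end{equation}
Testing with $1$ and $|x-\bar x|^2$ shows that $\nu(\partial D)=c_*>0$ and $\mm\ne0$. We normalise $c_*=1$. Below, $\|\cdot\|$ is the norm of $L^2(\mm)$. Testing with $F^2$ gives
\begin{equation}\label{eq:energy}
 2\|\pi_\theta DF\|^2\le\sup F^2+2\sup|F|\int|\Delta_\theta F|\,d\mm.
\end{equation}

For small $\rho$, let $v^\rho$ be a mollification of $v$ with $|v^\rho-v|\le\rho^4$. Put $T(x,\theta)=\Delta_\theta v^\rho(x)\ge0$. By \eqref{eq:jensen},
\begin{equation}\label{eq:Tint}
 \int T(x+h,\theta)\,d\mm\le2|h|+2\rho^4.
\end{equation}
With $L=\log(1/\rho)$, define
\[
 \Phi_\rho(x,k)=\frac1L\int_{\rho^2}^\rho\frac{v^\rho(x+tk)-v^\rho(x)}{t}\,\frac{dt}t,\qquad
 R_t=\pi_\theta\bigl(Dv^\rho(x+tk)-Dv^\rho(x)\bigr),
\]
\[
 \Psi_\rho(k)=\pi_\theta D_x\Phi_\rho(x,k)=\frac1L\int_{\rho^2}^\rho R_t\,\frac{dt}{t^2}.
\]
The function $\Phi_\rho(x,\cdot)$ is $1$-Lipschitz, vanishes at $0$, and has Hessian in $\Gamma$. For $k,k'$ in a bounded set and $\rho^2\le t\le\rho$, \eqref{eq:energy} and \eqref{eq:Tint} give
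\begin{equation}\label{eq:L2}
 \|R_t\|\le Ct,\qquad \|\Psi_\rho(k)-\Psi_\rho(k')\|^2\le C|k-k'|.
\end{equation}

\emph{Step 2. For each $k$, $\|\Psi_\rho(k)\|\to0$ as $\rho\to0$.} Fix $\eps>0$ and a point $(x,\theta)$ with $|k\cdot\theta|\ge\eps$. Write $A=D^2v^\rho(x+tk)$ and $T=T(x+tk,\theta)$. By \eqref{eq:rankone},
\[
 |\partial_tR_t|\le C\sqrt{T\tr A},\qquad A[k]\ge\tfrac12\eps^2\tr A-C_\eps T.
\]
Let $I=\int_{\rho^2}^\rho T\,dt/t^2$, and let $t_*$ be the point of $[\rho^2,\rho]$ nearest to $I^{-1/2}$. Then $\int_{\rho^2}^{t_*}T\,dt\le1$. Since $\int_{\rho^2}^{t_*}A[k]\,dt\le2|k|$, we get $\int_{\rho^2}^{t_*}\tr A\,dt\le C_\eps$. By Fubini's theorem and the Cauchy--Schwarz inequality,
\[
 \int_{\rho^2}^{t_*}|R_t|\frac{dt}{t^2}\le\frac{|R_{\rho^2}|}{\rho^2}+\int_{\rho^2}^{t_*}|\partial_tR_t|\frac{dt}t\le\frac{|R_{\rho^2}|}{\rho^2}+C_\eps\sqrt I.
\]
The integral over $[t_*,\rho]$ is at most $2\sqrt I$, because $|R_t|\le2$. By \eqref{eq:Tint}, $\int I\,d\mm\le CL$. Therefore
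\[
 \int_{\{|k\cdot\theta|\ge\eps\}}|\Psi_\rho(k)|^2\,d\mm\le\frac{C_\eps}L\to0.
\]
For every $\theta$, one of the $2n$ vectors $k'=k\pm\sqrt n\,\eps e_i$ satisfies $|k'\cdot\theta|\ge\eps$. Applying the last estimate to these vectors and using \eqref{eq:L2}, we get $\limsup\|\Psi_\rho(k)\|^2\le C\eps$. This proves the claim.

\emph{Step 3. Comparison with the point $\bar x$.} Fix $k$, and let $F=\Phi_\rho(\cdot,k)-\Phi_\rho(\bar x,k)$. Then $|F|\le2|k|$ and $\Delta_\theta F\ge-T(x,\theta)/(L\rho^2)$, where $\int T\,d\mm\le2\rho^4$. Let $\zeta=C-|x|^2$ be positive on $\overline D$, and let $F_-=\max\{-F,0\}$. Testing \eqref{eq:jensen} with $\zeta F_-^3$ and using Step 2, we get
\[
 0\le\int\Delta_\theta(\zeta F_-^3)\,d\mm\le-2m\int F_-^3\,d\mm+o(1).
\]
So $F_-\to0$ in $L^3(\mm)$. Also, by \eqref{eq:L2},
\[
 \bigl\|\pi_\theta\bigl(D_k\Phi_\rho(x,k)-Dv^\rho(x)\bigr)\bigr\|=\Bigl\|\frac1L\int_{\rho^2}^\rho R_t\,\frac{dt}t\Bigr\|\le C\rho.
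\]
We can therefore choose a sequence $\rho\to0$ along which $\Phi_\rho(\bar x,\cdot)\to\Phi_0$ locally uniformly and, for $\mm$-almost every $(x,\theta)$,
\begin{gather}
 \liminf\Phi_\rho(x,k)\ge\Phi_0(k)\quad\text{for all }k,\label{eq:mono}\\
 \pi_\theta\bigl(D_k\Phi_\rho(x,\cdot)-Dv^\rho(x)\bigr)\to0\quad\text{in }L^2_{\rm loc}(\R^n).\label{eq:tang}
\end{gather}
At such a point, let $p_0$ be a limit point of $\pi_\theta Dv^\rho(x)$. By \eqref{eq:tang}, along a subsequence $\Phi_\rho(x,k)\to p_0\cdot k$ on $\theta^\perp$. By \eqref{eq:mono}, $\Phi_0\le p_0\cdot k$ on $\theta^\perp$, with equality at $0$. Since $\Phi_0$ is subharmonic on $\theta^\perp$,
\begin{equation}\label{eq:lin}
 \Phi_0(k)=p_0\cdot k\qquad\text{on }\theta^\perp.
\end{equation}

\emph{Step 4. The direction is unique.} Every blow-up $v_0$ at $\bar x$ has positive mean on $\partial B_1$. Otherwise $v_0$ would be harmonic in $B_1$, hence linear there because $|A|\le\tr A$ on $\Gamma$. This contradicts Lemma \ref{lem:clarke}\,(b). By compactness these means are bounded below. So $\Phi_0$ has positive mean on $\partial B_1$ and is not linear.

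Suppose that $\Phi_0$ were linear on two different hyperplanes through $0$. After subtracting a linear function, it would vanish on both. It is Lipschitz and subharmonic, and the four wedges between the hyperplanes have opening less than $\pi$. The Phragm\'en--Lindel\"of principle would give $\Phi_0\le0$, and so $\Phi_0\equiv0$, which is impossible. By \eqref{eq:lin}, there is therefore $e\in\Sph$ such that $\theta=\pm e$ for $\mm$-almost every $(x,\theta)$.

\emph{Step 5. Conclusion.} Let $H=\bar x+e^\perp$. Testing \eqref{eq:jensen} with $\zeta\,((x-\bar x)\cdot e)^2$ shows that $x\in H$ for $\mm$-almost every $(x,\theta)$. Regarded as a measure on $H\cap D$, $\mm$ thus satisfies $\Delta_H\mm=-\delta_{\bar x}$, so it has a positive density. By \eqref{eq:lin}, $\pi_eDv^\rho$ converges almost everywhere on $H\cap D$ to a constant vector. Hence $v$ is affine on $H\cap D$.

By Lemma \ref{lem:clarke}\,(c), at each $x\in H\cap D$ the jump is
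\[
 \kappa(x)=\diam\partial v(x)=\lim\bigl(\Phi_\rho(x,e)+\Phi_\rho(x,-e)\bigr).
\]
So \eqref{eq:mono} gives $\kappa(x)\ge\kappa(\bar x)>0$ almost everywhere, and then everywhere by upper semicontinuity. No point of $H\cap D$ has a barrier, by the maximum principle on $H\cap D$. The same argument can therefore be started at any such point, and it produces the same hyperplane. It follows that $\kappa$ is constant.
\end{proof}

\subsection{Three-point function along a crease}

For $x\in D$, put $\Lambda_D(x)=\frac12\kappa\,\lambda(H\cap D)$ if $x$ lies on a crease $H\cap D$ with jump $\kappa$, and $\Lambda_D(x)=0$ otherwise. The local finiteness noted above shows that $\Lambda_D$ is upper semicontinuous.

\begin{proposition}\label{prop:sharp}
Let $\bar x\in D$ and $\eps,\gamma\in(0,1)$. There is a neighbourhood $U$ of $\bar x$ such that, for all large $j$, the function $u_j$ satisfies

\emph{(a)} $\cP(\eps M_j,e^{-\gamma M_j},U)$, if $\bar x$ lies on no crease with $\kappa\ge\eps$;

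\emph{(b)} $\cP(\eps M_j,e^{-(\Lambda_D(\bar x)+\gamma)M_j},U)$ in every case.
\end{proposition}

\begin{proof}
(a) If $\diam\partial v(\bar x)<\eps$, the claim follows from Lemma \ref{lem:clarke}\,(a). Otherwise $\bar x$ lies on no crease, so by Proposition \ref{prop:flat} there is a barrier $w$ at $\bar x$. Use \eqref{eq:Theta} for $u_j$, on the set where $x\in D$ and $\psi>0$, with
\[
 c=0,\quad \psi=w-\frac{u_j}{M_j},\quad \beta=\frac\gamma4,\quad K=2M_j,\quad K_0=\frac{\eps M_j}2,\quad \ell(1+r_1)=e^{-\gamma M_j/4}.
\]
For large $j$ we have $\psi<0$ on $\partial D$, so a positive maximum of $Z$ is interior. There \eqref{eq:key} gives $\Delta_\theta w\le o(1)$, which is impossible. Thus $Z\le0$. Near $\bar x$ the function $\psi$ has a positive lower bound, and $\ell\ge e^{-3\gamma M_j/4}$. So \eqref{eq:out} gives (a).

(b) We may assume that $\bar x$ lies on a crease $H\cap D$ with normal $e$ and jump $\kappa\ge\eps$. Choose $\beta>\frac12\lambda(H\cap D)$ and $\gamma'>0$ such that
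\begin{equation}\label{eq:choice}
 \gamma'+\beta(\kappa+\gamma')<\Lambda_D(\bar x)+\gamma.
\end{equation}
There are a smooth domain $E\Subset H\cap D$ containing $\bar x$, a smooth positive weight $\phi'\le\phi$, and a first Dirichlet eigenfunction $\varphi>0$ on $E$, such that $-\Delta_H\varphi=\lambda'\phi'\varphi$ with $\lambda'<4\beta^2$. For $s>0$ let $\psi=\varphi/\sqrt{\varphi+s}$. Then
\[
 \Delta_H(\psi^2)+4\beta^2\phi\psi^2\ge\frac{2s^2|\nabla\varphi|^2}{(\varphi+s)^3}+\phi'\psi^2\Bigl(4\beta^2-\lambda'-\frac{\lambda's}{\varphi+s}\Bigr).
\]
For a large fixed $N$, the last bracket is positive where $\varphi\ge Ns$. Where $\varphi\le Ns$ and $s$ is small, the first term is of order $1/s$ by Hopf's lemma, while the second is $O(s)$. We fix $s$ so that
\begin{equation}\label{eq:eigen}
 \Delta_H(\psi^2)+4\beta^2\phi\psi^2>0\qquad\text{on }\overline E,
\end{equation}
and extend $\psi$ to be constant in the direction $e$.

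Choose $h>0$ so small that the cylinder $\mathcal C=\overline E+[-h,h]e$ lies in $D$, meets no other crease with jump at least $\eps/2$, and satisfies $\diam\partial v<\kappa+\gamma'$ on $\mathcal C$. Use \eqref{eq:Theta} for $x\in\mathcal C$, with
\[
 c=0,\qquad w=\psi,\qquad K=(\kappa+\gamma')M_j,\qquad K_0=\frac{\eps M_j}2,\qquad \ell(1+r_1)=e^{-\gamma'M_j}/\max(1,\sup\psi^2).
\]
By Lemma \ref{lem:clarke}\,(a), $\cS\le K$ for all chords in question when $j$ is large.

Suppose that $Z$ has a positive maximum for infinitely many $j$. There $\cS>K_0$. By part (a), applied with $\eps/2$ and $\gamma'$, the middle points converge along a subsequence to a point $x_*\in\overline E$. In particular, they avoid the top and bottom of $\mathcal C$, so the maxima are interior and Lemma \ref{lem:log} applies. We have $|J|\ge\eps M_j/2$. By Lemma \ref{lem:clarke}, every limit point of $J/M_j$ is a difference of two points of $\partial v(x_*)$, and so is parallel to $e$. Hence $\theta\to\pm e$ along a subsequence. Since $g_*\ge\phi(x_*)-o(1)$, \eqref{eq:key} gives in the limit
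\[
 4\beta^2\phi\psi^2+\Delta_H(\psi^2)\le0\qquad\text{at }x_*.
\]
This contradicts \eqref{eq:eigen}. Thus $Z\le0$ for large $j$, and (b) follows from \eqref{eq:out} and \eqref{eq:choice}.
\end{proof}

\subsection{Proofs of the upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\rho\le1$ with $\overline B_{2\rho}(x_0)\subset D$, and let $\Lambda_\rho$ be the maximum of $\Lambda_D$ on this ball. Cover the ball by finitely many neighbourhoods from Proposition \ref{prop:sharp}\,(b). For every $\eps\in(0,1)$ and all large $j$, we obtain
\[
 \cP\bigl(\eps M_j,\ e^{-(\Lambda_\rho+\eps)M_j},\ \overline B_\rho(x_j)\bigr).
\]
Proposition \ref{prop:crude} then gives $L_0\le\Lambda_\rho+\eps+C_n\eps/\rho$. Letting first $\eps\to0$ and then $\rho\to0$, we find $L_0\le\Lambda_D(x_0)$.

Since $L_0>0$, the point $x_0$ lies on a crease $H\cap D$, and $L_0\le\frac12\kappa\,\lambda(H\cap D)$. Both $H$ and $\kappa$ are determined by $\partial v(x_0)$, so they do not depend on $D$, and $\kappa\le2$. Letting $D$ increase to $\Omega$ completes the proof.
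\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}\,(i)]
If the estimate fails, there are solutions $u_j$ and points $x_j\to x_0\in\Omega$ with
\[
 |D^2u_j(x_j)|\ge j\,e^{(\Lambda(x_j)+\eps)M_j}.
\]
Proposition \ref{prop:crude}, with $K=2M_j$, shows that $M_j\to\infty$. After subtracting constants, a subsequence of $u_j/M_j$ converges locally uniformly. Theorem \ref{thm:rigid} then gives $\Lambda(x_0)+\eps\le L_0\le\Lambda(x_0)$, a contradiction.
\end{proof}

\section{Optimality of the exponent}

\begin{proof}[Proof of Theorem \ref{thm:domain}\,(ii)]
Let $x_0=0$, and let $H=\{x_1=0\}$ attain the maximum defining $\Lambda(0)$. Write $x=(x_1,x')$, extend $\phi$ smoothly, and fix $0<\lambda<\Lambda(0)$. Since $\Omega$ is convex, there are a smooth uniformly convex domain $\Omega_1\Supset\Omega$, and a smooth domain $E\Supset H\cap\Omega_1$ in $H$, such that $\lambda(E)>\lambda$. Let $\varphi>0$ be the corresponding eigenfunction. For small $h>0$, the function $\varphi(x')$ has a positive lower bound on the slab $\Omega_h=\Omega_1\cap\{|x_1|<h\}$.

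For small $\ell>0$, define
\[
 U(p,x')=\ell\cosh(\lambda p)\,\varphi(x'),\qquad \underline u(x)=\max_{p\in\R}\bigl(px_1-U(p,x')\bigr).
\]
At the maximising $p$ we have $x_1=U_p$, and hence
\[
 U\le C(|x_1|+\ell),\qquad |p|\le\lambda^{-1}\log(1+C|x_1|/\ell).
\]
For $i,k\ge2$,
\[
 \underline u_{11}=\frac1{U_{pp}},\qquad \underline u_{1i}=-\frac{U_{pi}}{U_{pp}},\qquad \underline u_{ik}=-U_{ik}+\frac{U_{pi}U_{pk}}{U_{pp}}=O(U).
\]
It follows that
\[
 \sigma_2(D^2\underline u)=-\frac{\Delta'U}{U_{pp}}+O(U^2)=\frac{\lambda(E)^2}{\lambda^2}\,\phi(0,x')+O\bigl((h+\ell)^2\bigr).
\]
We fix $h$ so that, for all small $\ell$, the function $\underline u$ is an admissible subsolution of $\sigma_2=\phi$ in $\Omega_h$.

Let $\overline u=\sqrt{M^2x_1^2+\ell^2}$. By \cite{CNS}, there is a smooth admissible solution of $\sigma_2(D^2u)=\phi$ in $\Omega_1$ with $u=\overline u$ on $\partial\Omega_1$. The function $\overline u$ is convex and $\sigma_2(D^2\overline u)=0$. Comparison with $\overline u$, and with $\overline u$ plus a paraboloid, gives
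\[
 \overline u-C_1\le u\le\overline u,
\]
where $C_1$ is independent of $M$ and $\ell$. By Lemma \ref{lem:lip}, $|Du|\le M+C$ in a fixed neighbourhood of $\overline\Omega$.

Now take $\ell=C_2e^{-\lambda M}$, with $C_2$ so large that $|p|\le M-C_1/h$ in $\Omega_h$ for large $M$. Then $\underline u\le(M-C_1/h)|x_1|$. So $\underline u\le u$ on $\partial\Omega_h$, and hence in $\Omega_h$. Taking $p=\pm1$ in the definition of $\underline u$, and $N=2+\varphi(0)\cosh\lambda$, we find
\[
 u(\pm N\ell e_1)\ge2\ell,\qquad u(0)\le\ell.
\]
Therefore $u_{11}\ge2/(N^2\ell)=C^{-1}e^{\lambda M}$ at some point within distance $N\ell$ of the origin. Since $\lambda<\Lambda(0)$ is arbitrary, replacing $M$ by $M-C$ proves the assertion. If $\phi$ is constant, a translation moves this point to the origin.
\end{proof}

\appendix

\section{Matrix inequalities}

Recall that $2\sigma_2(A)=(\tr A)^2-|A|^2$ and $\Gamma=\{\tr A\ge|A|\}$. Put
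\[
 S(A)=(\tr A)I-A,\qquad q(b)=\frac12\Bigl(\frac{(\tr b)^2}m-|b|^2\Bigr).
\]
Then $q(S(A))=\sigma_2(A)$ and $\langle S(A),A\rangle=2\sigma_2(A)$, and $S(A)\ge0$ for $A\in\Gamma$. If $\tr b>0$ and $q(b)\ge0$, then $b=S(A)$ for some $A\in\Gamma$. G\aa rding's inequality, which here is the reversed Cauchy--Schwarz inequality for a Lorentzian form, gives
\begin{equation}\label{eq:garding}
 \langle b,Y\rangle\ge2\sqrt{q(b)\,\sigma_2(Y)}\qquad\text{for }Y\in\Gamma.
\end{equation}

The next three identities follow by expanding $q$. For a unit vector $e$,
\begin{equation}\label{eq:noise}
 q(b+\alpha\,e\otimes e)=q(b)+\alpha\Bigl(\frac{\tr b}m-b[e]\Bigr)-\frac{m-1}{2m}\alpha^2.
\end{equation}
If $b\theta=0$ for a unit vector $\theta$, then
\begin{equation}\label{eq:sing}
 q(b)=-\tfrac12|b^\circ|^2,\qquad b^\circ=b-\frac{\tr b}m\,\pi_\theta.
\end{equation}
In block form, with $t=\tr a'/m$,
\begin{equation}\label{eq:block}
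 a=\begin{pmatrix}\alpha&\zeta^T\\ \zeta&a'\end{pmatrix},\qquad
 q(a)=t\alpha-\frac{m-1}{2m}\alpha^2-|\zeta|^2-\frac12|a'-tI|^2.
\end{equation}
If $a=S(A)$, then $A_{11}=t-\frac{m-1}m\alpha$.

Finally, for $A\in\Gamma$ and $\theta\in\Sph$, expanding the square and using $|A|\le\tr A$ gives
\begin{equation}\label{eq:rankone}
 |A-(\tr A)\,\theta\otimes\theta|^2\le2\,\langle\pi_\theta,A\rangle\tr A.
\end{equation}

\section{Lipschitz estimate}

\begin{lemma}\label{lem:lip}
Let $u\in C^2(\overline B_R)$ satisfy $D^2u\in\Gamma$ and $\sigma_2(D^2u)\le Q$, where $Q>0$. If $\tilde u$ is $L$-Lipschitz on $\overline B_R$, then
\[
 |Du(0)|\le L+16n\,R^{-1}\sup_{B_R}|u-\tilde u|+3\sqrt Q\,R.
\]
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. Put $s=2\sup|u-\tilde u|$ and $N=8ns+3\sqrt Q$. It suffices to show that
\[
 u(x)-u(y)-L|x-y|-N\bigl(|x-y|-\tfrac14|x-y|^2\bigr)-s\bigl(|x|^2+|y|^2\bigr)\le0
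\]
on $\overline B_1\times\overline B_1$. A positive maximum would be interior, with $x\ne y$. Let $x-y$ point along $e_1$, and let $X,Y$ be the Hessians at $x,y$. Moving $x$ with velocity $(\zeta_1,\xi')$ and $y$ with velocity $\xi=(\xi_1,\xi')$ gives
\[
 X[(\zeta_1,\xi')]-Y[\xi]+\tfrac12N(\zeta_1-\xi_1)^2\le2s\bigl(\zeta_1^2+\xi_1^2+2|\xi'|^2\bigr).
\]
In particular, $Y_{11}\ge N/2-2s>0$. Write $a=S(Y)$ as in \eqref{eq:block}, and put $\alpha_*=\max\{\alpha,t\}\ge Y_{11}$. Then $b=\diag(\alpha_*,a')$ satisfies $q(b)\ge q(a)\ge0$, so $\langle b,X\rangle\ge0$.

Contract the inequality for $\zeta_1=0$ with $a$, and add the inequality for $\xi=0$ and $\zeta_1^2=\alpha_*$. This gives $(N/2-4ns)\,\alpha_*\le2Q$. Both factors on the left are at least $\frac32\sqrt Q$, a contradiction.
\end{proof}

\end{document}
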